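# Affine Etingof traces and the affine Macdonald conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Etingof–Kirillov trace of an intertwiner for $U_v(\widehat{\mathfrak{sl}}_N)$ exactly, for every rank and every integer coupling. We deduce the affine Macdonald denominator and evaluation conjectures of Etingof and Kirillov, in the corrected form of Rains, Sun and Varchenko. The main tool is a new formula for Shiraishi's non-stationary Ruijsenaars function, which also proves his bispectral and Poincaré duality conjectures.

## 1. Introduction

Etingof [Et] showed that traces of intertwining operators solve the Calogero–Sutherland model. Xu [Xu] sought explicit formulas for these traces and found one for $\mathfrak{gl}_n$ at special highest weights. In finite type A the problem is solved, also for quantum groups, by [EK1] and [NS].

Etingof and Kirillov [EK2] used quantum affine traces to define affine Macdonald polynomials, and proposed affine versions of Macdonald's conjectures. The best previous results known to me are the following.

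- Sun [Su] computed the trace for $\widehat{\mathfrak{sl}}_2$ with values in the three-dimensional representation. Rains, Sun and Varchenko [RSV] corrected the denominator and evaluation conjectures and proved them in that case.
- Neguţ [Ne] related the differential limit to affine Laumon spaces.
- Shiraishi [Sh] introduced an explicit series $f$, conjectured two dualities for it, and predicted that it agrees with the affine Macdonald polynomials up to normalization. Langmann, Noumi and Shiraishi [LNS] conjectured a non-stationary equation for $f$ and proved its trigonometric limit.
- Di Francesco and Kedem [DK] treat the Toda limit of $f$. Koroteev [Ko] identifies its stationary limit with the elliptic Ruijsenaars eigenfunction.

The results below hold without any degeneration.

### Notation

Fix $N\ge2$. Let $Q\supset Q_+$ be the root lattice of $\widehat{\mathfrak{sl}}_N$ and its positive cone, with simple roots $\alpha_i$ ($i\in\mathbb Z/N$) and $\delta=\sum\alpha_i$. The Weyl group $W$ has simple reflections $r_i$. Write $\bar\nu$ for the image of $\nu$ in $Q/\mathbb Z\delta=\bigoplus_{i=1}^{N-1}\mathbb Z\alpha_i$.

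Take variables with $x_{j+N}=px_j$ and $s_{j+N}=\kappa s_j$. Put $x^{\alpha_i}=x_{i+1}/x_i$ and $s^{\alpha_i}=s_{i+1}/s_i$. Write $(z)_m=(z;q)_m$. Infinite products are formal series over $\Bbbk=\mathbb Q(q,t)$. The symbol $\prod'_\alpha$ runs over the positive roots, with each $n\delta$ counted $N$ times. Put

$$\Pi(x)={\prod_\alpha}'\frac{(qx^\alpha)_\infty}{(qx^\alpha/t)_\infty},\qquad \Delta(x)={\prod_\alpha}'\frac{(x^\alpha)_\infty}{(tx^\alpha)_\infty},\qquad E=\Pi\Delta=\sum_\beta E_\beta x^\beta,$$

$$\varepsilon_n=\frac{(1-t^n)(q^nt^{-n}-1)}{1-q^n},\qquad H(p,\kappa)=\exp\Big(-\sum_{n\ge1}\frac{\varepsilon_{Nn}\,p^n}{n(1-p^n)(1-\kappa^n)}\Big).$$

In the form given in [LNS, Theorem 3.2], Shiraishi's series is

$$f(x|s)=\sum_\theta\prod_{i=1}^N\prod_{l>i}\Bigg[\Big(\frac{x_l}{x_i}\Big)^{\theta_{il}}\prod_{i<j\le l}\frac{(tw^l_j/w^l_i)_{\theta_{il}}}{(qw^l_j/w^l_i)_{\theta_{il}}}\prod_{i\le j<l}\frac{(qw^{l-1}_j/tw^l_i)_{\theta_{il}}}{(w^{l-1}_j/w^l_i)_{\theta_{il}}}\Bigg].\tag{1.1}$$

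Here $\theta_{il}=\theta_{i+N,l+N}\in\mathbb N$ for $i<l$, with $\theta_{il}=0$ for $l\gg i$, and $w_j^l=s_jq^{-\sum_{a>l}\theta_{ja}}$. The $q$-binomial theorem gives $f(x|0)=\Pi(x)$. Let $\varphi=f/\Pi(x)$, expanded in the $x^{\alpha_i}$ and $s^{\alpha_i}$.

**Theorem A.** Write each $r\in\mathbb Q_{>0}$ as $b_r/a_r$ in lowest terms. Then

$$\varphi(x|s)=\sum_{(\beta_r)}q^{\frac12\sum_{r,r'}\min(a_rb_{r'},\,a_{r'}b_r)(\beta_r,\beta_{r'})}\prod_rE_{\beta_r}\,x^{a_r\beta_r}s^{b_r\beta_r},$$

summed over finitely supported families $\beta_r\in Q_+$. In particular $\varphi(x|s)=\varphi(s|x)$, and $\varphi$ is invariant under $t\mapsto q/t$.

The last sentence is Conjecture 1.5 of [Sh]. The non-stationary equation of [LNS] is proved along the way, as (4.1).

Now let $q=v^2$ and $t=q^{k+1}$ with $k\in\mathbb N$. Let $U=U_v(\widehat{\mathfrak{sl}}_N)$, with coproduct

$$\mathsf e_i\mapsto\mathsf e_i\otimes1+K_i\otimes\mathsf e_i,\qquad \mathsf f_i\mapsto\mathsf f_i\otimes K_i^{-1}+1\otimes\mathsf f_i.$$

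Let $V$ be the evaluation module $\mathrm{Sym}^{Nk}\mathbb C^N$. Its zero weight space is spanned by one vector $\omega$. For generic $\lambda$ the Verma module has a unique intertwiner $\Phi_\lambda:M_\lambda\to M_\lambda\hat\otimes V$ with $m_\lambda\mapsto m_\lambda\otimes\omega+\cdots$. Writing $x^\beta=e^{-\beta}$, define

$$\Xi(x|\lambda)\,\omega=\sum_\beta x^\beta\operatorname{tr}_{M_\lambda[\lambda-\beta]}\Phi_\lambda,\qquad \Omega(x)={\prod_\alpha}'\prod_{j=1}^k(1-q^jx^\alpha).$$

**Theorem B.** With $s^\beta=q^{-(\lambda+\rho,\beta)}$,

$$\Xi(x|\lambda)=(p;p)_\infty\,H(p,\kappa)\,\Omega(x)\,f(x|s).$$

For dominant integral $\mu$, let $\chi_\mu=e^{\mu+k\rho}+\cdots$ be the corresponding trace over the integrable module $L_{\mu+k\rho}$. The affine Macdonald polynomial is $J_\mu=\chi_\mu/\chi_0$. Define the point $s_\mu$ by $s_\mu^\beta=q^{-(\mu,\beta)}t^{-(\rho,\beta)}$, and put $\kappa_\mu=s_\mu^\delta$. Evaluation at $q^\nu t^\rho$ means $e^\eta\mapsto q^{(\eta,\nu)}t^{(\eta,\rho)}$.

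**Theorem C.** For all $N\ge2$, $k\ge0$ and dominant integral $\mu,\nu$:

$$\chi_0=e^{k\rho}\prod_{j=1}^k\Bigg[\frac{(q^jp;p)_\infty}{(q^{Nj}p;p)_\infty}\prod_{\alpha>0}(1-q^je^{-\alpha})^{\operatorname{mult}\alpha}\Bigg],\tag{1.2}$$

$$J_\mu(t^\rho)=t^{(\mu,\rho)}\prod_{j=1}^k\frac{(q^{-j};\kappa_\mu)_\infty(q^{-Nj};\kappa_0)_\infty}{(q^{-Nj};\kappa_\mu)_\infty(q^{-j};\kappa_0)_\infty}\prod_{\alpha>0}\prod_{j=0}^k\Big(\frac{1-q^{-j}s_\mu^\alpha}{1-q^{-j}s_0^\alpha}\Big)^{\operatorname{mult}\alpha},\tag{1.3}$$

$$J_\mu(q^\nu t^\rho)/J_\mu(t^\rho)=J_\nu(q^\mu t^\rho)/J_\nu(t^\rho).\tag{1.4}$$

Formulas (1.2) and (1.3) are the two conjectures of [RSV], whose $q$ and $\mathsf k$ are our $v$ and $k+1$. The evaluations converge as series in $q^{-1}$, and absolutely for large $|q|$. Formula (1.3) gives the continuation to $|q|>1$.

**Method.** We reduce each identity to rank one, as in [Cha] and [EV], using a rank-one form of Cherednik's $SL_2(\mathbb Z)$-action [Che]. Real roots determine each identity only up to a function of $p$ and $\kappa$. We find that function from a limit at fixed level.

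## 2. The quantum torus and rank one

In §§2–4, $t$ is an indeterminate. Let $X_j,Y_j$ ($1\le j\le N$) be invertible, with $Y_jX_j=qX_jY_j$ and all other pairs commuting. Let $p,\kappa$ be central, and set $X_{j+N}=pX_j$, $Y_{j+N}=\kappa Y_j$. Then $Y^\gamma X^\beta=q^{(\beta,\gamma)}X^\beta Y^\gamma$.

Let $\mathbb T$ be the algebra of series $\sum_{\beta,\gamma\in Q_+}c_{\beta\gamma}X^\beta Y^\gamma$. We adjoin Laurent monomials when needed, and always write $X$ to the left of $Y$. Put $F=f(X|Y)\in\mathbb T$.

Define algebra maps $\tau_X$ and $\tau_Y$ as follows: $\tau_X$ fixes $X_j$ and sends $Y_j\mapsto X_jY_j$, while $\tau_Y$ fixes $Y_j$ and sends $X_j\mapsto X_jY_j$. Thus

$$\tau_X(Y^\beta)=\tau_Y(X^\beta)=Z^\beta:=q^{(\beta,\beta)/2}X^\beta Y^\beta.$$

Fix $i$. In this section write $1,2$ for the indices $i,i+1$, and put $z=X^{\alpha_i}$, $u=Y^{\alpha_i}$, $\zeta=Z^{\alpha_i}$. The part of $F$ with $X$-degree in $\mathbb N\alpha_i$ is

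$$F_i=\sum_mc_mz^m\frac{(tu)_m}{(qu)_m},\qquad c_m=\frac{(t)_m}{(q)_m}\Big(\frac qt\Big)^m.$$

At $u=q^{-n}/t$ this is the two-variable Macdonald polynomial $P_{(n)}$ divided by its leading monomial. Hence Macdonald's difference equation and Pieri rule [M, VI.4 and VI (6.24)] give

$$DF_i=F_i(Y_1+Y_2),\qquad D=\frac{1-z/t}{1-z}Y_1+\frac{1-tz}{1-z}Y_2,\tag{2.1}$$

$$F_i^{-1}\Big(\sum_{m+n=r}c_mc_nX_1^{-m}X_2^{-n}\Big)F_i=\sum_{m+n=r}c_mc_nX_1^{-m}X_2^{-n}\frac{(tu)_m(q^{1-n}u/t)_m}{(qu)_m(q^{-n}u)_m}.\tag{2.2}$$

In particular,

$$F_i^{-1}(X_1+X_2)F_i=M:=X_1+X_2a(u),\qquad a(u)=\frac{(1-tu)(1-qu/t)}{(1-u)(1-qu)}.$$

Let $\mathcal B_i$ be the algebra generated by $D$, $X_1+X_2$, $(X_1X_2)^{\pm1}$, $(Y_1Y_2)^{\pm1}$, $p^{\pm1}$, $\kappa^{\pm1}$ and the $X_j^{\pm1},Y_j^{\pm1}$ with $j\not\equiv i,i+1$. Put $\mathcal A_i=F_i^{-1}\mathcal B_iF_i$. It has the same generators, with the first two replaced by $Y_1+Y_2$ and $M$.

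Let $E_\circ(u)=\frac{(u)_\infty(qu)_\infty}{(tu)_\infty(qu/t)_\infty}$, so that $E_\circ(qu)/E_\circ(u)=a(u)$. Let $r_i$ exchange $X_1\leftrightarrow X_2$ and $Y_1\leftrightarrow Y_2$. Then

$$\sigma_i(G)=E_\circ(u)\,r_i(G)\,E_\circ(u)^{-1}$$

is an automorphism of the algebra of Laurent polynomials in $X$ with coefficients rational in $Y$.

Call a series $G=\sum_{\beta\in Q_+}X^\beta G_\beta(Y)$ with rational coefficients *$\sigma_i$-invariant* if it is so term by term:

$$G_\beta=\frac{E_\circ(q^{(\beta,\alpha_i)}u)}{E_\circ(u)}\;r_i(G_{r_i\beta})\quad\text{for all }\beta\in Q.\tag{2.3}$$

These series form an algebra. It contains the inverse and logarithm of each of its elements with $G_0=1$.

**Lemma 2.1.**

(a) $\sigma_i$ fixes $\mathcal A_i$ pointwise. The $X$-support of an element of $\mathcal A_i$ and the $Y$-support of an element of $\mathcal B_i$ are $r_i$-stable.

(b) $\tau_X\mathcal B_i\subset\mathcal B_i$ and $\tau_Y\mathcal A_i\subset\mathcal A_i$.

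(c) $F_i=\tau_X(F_i)\Delta_\circ(\zeta)\tau_Y(F_i)$, where $\Delta_\circ(\zeta)=(\zeta)_\infty/(t\zeta)_\infty$.

(d) For each monomial $\mathsf m$, the space $\mathcal A_i\cap\mathsf m\,\Bbbk[[z,u]]$ is finite-dimensional.

*Proof.* (a) The identity $a(1/u)=a(u/q)$ shows that $\sigma_i$ fixes the generators of $\mathcal A_i$. The generators of $\mathcal B_i$ are Laurent polynomials in $Y$ with coefficients rational in $X$. They are fixed by the automorphism $X_1\leftrightarrow X_2$, $Y_1\leftrightarrow tY_2$.

(b) We have $(q-1)\tau_X(D)=[D,X_1+X_2]$ and $(q-1)\tau_Y(M)=[Y_1+Y_2,M]$. The other generators are immediate.

(c) Apply $\tau_X$ to

$$[D,X_1^{-1}+X_2^{-1}]\,F_i=F_i\,[Y_1+Y_2,\;X_1^{-1}a(u)+X_2^{-1}].$$

This gives $D\tau_X(F_i)=\tau_X(F_i)(Y_1a(\zeta)+Y_2)$. A direct check gives $(Y_1a(\zeta)+Y_2)\Delta_\circ(\zeta)=\Delta_\circ(\zeta)\tau_Y(D)$. Together with $\tau_Y$ applied to (2.1), these show that the right side of (c) satisfies (2.1). A solution of (2.1) equal to $1$ at $z=0$ is unique.

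(d) Let $G\ne0$ lie in this space. By (a), the $z$-degrees in $G$ and the $u$-degrees in $F_iGF_i^{-1}$ are bounded in terms of $\mathsf m$ alone. These two series have the same terms of lowest total degree. So the order of vanishing of $G$ is bounded. ∎

Grade monomials modulo powers of $z$ and $u$, and call the homogeneous pieces *$i$-components*. Let $\hat{\mathcal A}_i,\hat{\mathcal B}_i\subset\mathbb T$ be the subalgebras of series whose $i$-components lie in $\mathcal A_i$ and $\mathcal B_i$ respectively. Then $F_i\hat{\mathcal A}_i=\hat{\mathcal B}_iF_i$, and (b) holds for these algebras. Each contains the inverse of any of its elements whose degree-zero component is $1$.

We will use that **a $W$-stable subset of $Q_+$ lies in $\mathbb N\delta$**. Indeed, any other $\beta\in Q_+$ has $(\beta,\beta)>0$, so some $r_i$ lowers its height.

## 3. The structure of $F$ at a simple root

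**Proposition 3.1.** For every $i$, the series $F_i^{-1}F$ lies in $\hat{\mathcal A}_i$ and is $\sigma_i$-invariant.

*Proof.* We first work with $n$ independent pairs $X_j,Y_j$ and the root lattice of $\mathfrak{gl}_n$, where §2 applies verbatim. With $Y'_j=q^{-\theta_j}Y_j$, put

$$R_l=\sum_{\theta\in\mathbb N^{l-1}}\prod_{j<l}\Big(\frac{X_l}{X_j}\Big)^{\theta_j}\prod_{i<j\le l}\frac{(tY_j/Y_i)_{\theta_i}}{(qY_j/Y_i)_{\theta_i}}\prod_{i\le j<l}\frac{(qY'_j/tY_i)_{\theta_i}}{(Y'_j/Y_i)_{\theta_i}}.$$

Normal ordering shows that $F^{[n]}=R_2R_3\cdots R_n$ is the Noumi–Shiraishi series.

*Step 1: $R_l\in\hat{\mathcal A}_i$ if $i+1<l$.* Let $A(y)=(ty)_\infty/(qy)_\infty$ and $B(y)=(qy/t)_\infty/(y)_\infty$. The factors attached to two indices $j<j'$ equal

$$\frac{A(Y_{j'}/Y_j)}{A(Y_{j'}/Y'_j)}\cdot\frac{B(Y'_{j'}/Y_j)}{B(Y'_{j'}/Y'_j)},$$

with the second ratio omitted if $j'=l$.

Fix $r=\theta_i+\theta_{i+1}$ and all other $\theta_j$. The factors involving an index outside $\{i,i+1\}$ multiply to $G(Y_i,Y_{i+1})\,G'(Y'_i,Y'_{i+1})$. Here $G$ and $G'$ are series whose $i$-components are Laurent polynomials in $Y$, symmetric in the displayed pair. The remaining factors are exactly those on the right of (2.2).

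So this part of $R_l$ is a monomial in the other $X_j$, times $G'\cdot(2.2)\cdot G$. It lies in $\hat{\mathcal A}_i$. Only finitely many such parts contribute to each $i$-component.

*Step 2: $F^{[n]}\in F_{n-1}\hat{\mathcal A}_{n-1}$.* Since $R_2=F_1$, Step 1 gives $F^{[n]}\in F_1\hat{\mathcal A}_1$. By [NS] (see [LNS, §2.1]), $D^\pm F^{[n]}=F^{[n]}\sum_jY_j^{\pm1}$, where

$$D^\pm=\sum_j\prod_{l>j}\frac{1-t^{\mp1}X_l/X_j}{1-X_l/X_j}\prod_{l<j}\frac{1-t^{\pm1}X_j/X_l}{1-X_j/X_l}\;Y_j^{\pm1}.$$

Either equation determines $F^{[n]}$ from its leading term. The automorphism $X_j\mapsto X_{n+1-j}^{-1}$, $Y_j\mapsto Y_{n+1-j}^{-1}$ exchanges the two equations, so it fixes $F^{[n]}$. It sends $F_1,\mathcal A_1$ to $F_{n-1},\mathcal A_{n-1}$.

*Step 3.* Let $n=(L+1)N$ with $L\ge1$, and split the indices into blocks $\{bN+1,\dots,bN+N\}$ for $0\le b\le L$. Put

$$S_L=R_{n-N+1}\cdots R_n=(F^{[n-N]})^{-1}F^{[n]},\qquad G_L=F_{n-1}^{-1}S_L.$$

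The series $F^{[n-N]}$ and $F_{n-1}$ involve disjoint variables. Therefore $G_L\in\hat{\mathcal A}_i$ for every $i$ in $I=\{N-1,2N-1,\dots,n-1\}$: use Step 2 for $i=n-1$ and Step 1 for the others.

Grade monomials modulo all $X^{\alpha_i},Y^{\alpha_i}$ with $i\in I$. A component of $G_L$ lies in a completed tensor product of spaces $\mathsf m_b\Bbbk[[z,u]]$, one for each block. Its coefficient at any monomial of the blocks other than $b$ lies in the finite-dimensional space of Lemma 2.1(d) for block $b$. Hence the component is a finite sum of tensors whose $b$-th factor lies in the algebra $\mathcal A$ of block $b$.

*Step 4: folding.* Define a linear map $\pi$ to $\mathbb T$ as follows. In block $b$ substitute $X_{bN+j}\mapsto p^bX_j$ and $Y_{bN+j}\mapsto\kappa^bY_j$. Then multiply the blocks in the order $L,L-1,\dots,0$. By Step 3,

$$\pi(S_L)=F_{N-1}\,\pi(G_L)\in F_{N-1}\hat{\mathcal A}_{N-1}.$$

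The terms of $S_L$ are indexed by $\theta_{jl}$ with $1\le j<l$ and $n-N<l\le n$. Extend $\theta$ by zero for $j\le0$, and then periodically. After normal ordering $S_L$, the variable $Y_j$ in $R_l$ has become $Y_jq^{-\sum_{l<a\le n}\theta_{ja}}$. Under $\pi$ it also passes the $X$'s of the lower blocks, which adds the exponent

$$-\sum_{m\ge1}\ \sum_{n-N<a\le n}\theta_{j-mN,a}=-\sum_{a>n}\theta_{ja}.$$

So $Y_j$ becomes $w^l_j$. By periodicity, the product in (1.1) may be taken over $n-N<l\le n$ and all $i<l$. Thus $\pi(S_L)$ is a partial sum of (1.1), and every omitted term is divisible by $p^L$.

Letting $L\to\infty$ gives $F_{N-1}^{-1}F\in\hat{\mathcal A}_{N-1}$. The cyclic symmetry of (1.1) gives the other $i$.

Finally, the coefficients of $F_i^{-1}F$ have denominators $1-q^mY^\alpha$ with $\alpha$ a positive root. Their $i$-components are obtained by expanding the denominators with $\alpha\ne\alpha_i$. This expansion is injective and commutes with $r_i$. So Lemma 2.1(a) gives (2.3). ∎

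## 4. Proof of Theorem A

We prove

$$F=\tau_X(F)\,\Delta(Z)\,\tau_Y(F).\tag{4.1}$$

Since $\tau_Y$ is conjugation by a Gaussian in $Y$, this is the eigenvalue equation for the non-stationary $\mathcal T$-operator of [LNS, §4]. Its Toda counterpart is the fermionic recursion of [BF]. Call the right side $F'$.

### 4.1 Equality up to a central factor

Write $F=GF_i$ with $G\in\hat{\mathcal B}_i$, and $\Delta(X)=\Delta_\circ(z)\Delta^\perp(X)$. Since $r_i$ permutes the positive roots other than $\alpha_i$, we have $\Delta^\perp(X)\in\hat{\mathcal B}_i$. So $\Delta^\perp(X)F=F_iG'$ with $G'\in\hat{\mathcal A}_i$. By Lemma 2.1(b,c),

$$F'=\tau_X(G)\,F_i\,\tau_Y(G')\in F_i\hat{\mathcal A}_i.$$

Thus $F^{-1}F'\in\hat{\mathcal A}_i$ and $F'F^{-1}\in\hat{\mathcal B}_i$ for all $i$. By Lemma 2.1(a), $F^{-1}F'=C_1(p,Y)$ and $F'F^{-1}=C_2(X,\kappa)$.

Both sides of $FC_1=C_2F$ are normally ordered, so $fC_1=C_2f$ as commutative series. Hence $C_1=C_2$, and $F'=C(p,\kappa)F$.

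### 4.2 A limit at fixed level

Let $\lim$ denote the iterated limit $s^{\alpha_1}\to0,\dots,s^{\alpha_{N-1}}\to0$ with $\kappa$ fixed. Order $Q/\mathbb Z\delta$ lexicographically, so that $s^\nu\to0$ if $\bar\nu>0$ and $s^\nu\to\infty$ if $\bar\nu<0$. On rational functions with finite limit, $\lim$ is a ring homomorphism that is unaffected by $q$-shifts. Let $\mathrm{CT}$ extract the terms $x^{n\delta}$ of a series.

**Lemma 4.1.** We have

$$\mathrm{CT}\log\lim f=\mathcal L(p,\kappa):=N\sum_{n\ge1}\frac{p^n}{n(1-p^n)}\Big(\frac{1-t^n}{1-q^n}+\frac{\varepsilon_n}{1-\kappa^n}\Big).$$

*Proof.* In (1.1), a ratio with $j\not\equiv i$ tends to $1$ or to $(t/q)^{\pm\theta_{il}}$, and the two limits cancel when $i<j<l$. The ratios with $j\equiv i$ depend only on the $i$-th row of $\theta$. So $\lim f=\prod_{i=1}^Nf^{(i)}$, where $f^{(i)}$ is a sum over the $i$-th row.

The series $f^{(i)}$ involves only nonnegative powers of $p$ and of $x_j/x_i$ ($1\le j\le N$, $j\ne i$). Therefore $\mathrm{CT}\log f^{(i)}=\log\mathrm{CT}f^{(i)}$. The series $\mathrm{CT}f^{(i)}$ is the subsum with $\theta_{il}=0$ for $l\not\equiv i$, which is (1.1) for $N=1$. By [LNS, Theorem 3.2] it equals

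$$\sum_{\text{partitions }\lambda}p^{|\lambda|}\prod_{\square\in\lambda}\frac{(1-tq^{a}\kappa^{-l})(1-t^{-1}q^{a+1}\kappa^{-l-1})}{(1-q^{a+1}\kappa^{-l})(1-q^a\kappa^{-l-1})},$$

where $a,l$ are arm and leg lengths. The $q,t$-Nekrasov–Okounkov formula [CNO; RW, Theorem 1.3] states that this sum is $\exp(\mathcal L/N)$. ∎

### 4.3 The central factor is 1

Let $\succ$ be a total group order on $Q$ with $\delta\succ0$. Expand each rational function $g$ of the $s^\beta$ as a series with well-ordered support, and let $\langle g\rangle_\succ$ be the part supported on $\mathbb Z\delta$. For $G=\sum X^\beta G_\beta(Y)$ put

$$\operatorname{tr}_\succ G=\sum_np^n\langle G_{n\delta}\rangle_\succ.$$

This vanishes on commutators, because $\langle\cdot\rangle_\succ$ is invariant under $q$-shifts. By the Campbell–Hausdorff formula, $\operatorname{tr}_\succ\log$ is additive on products of series with $G_0=1$.

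Now $\operatorname{tr}_\succ\log F_i=0$. By Proposition 3.1 and (2.3), the coefficients of $p^n$ in $\log(F_i^{-1}F)$ are $r_i$-invariant. Hence $\operatorname{tr}_\succ\log F$ is unchanged when $W$ acts on $\succ$.

Start with an order refining height, for which the expansions are Taylor expansions. Translations in $W$ act by $\nu\mapsto\nu+(\xi,\bar\nu)\delta$. So on any given finite set, some translate of this order agrees with the order $\succ_\infty$ that compares $\bar\nu$ first.

The expansion of a rational function depends only on which monomial of its denominator is smallest. We may therefore compute each coefficient of $\operatorname{tr}\log F$ using $\succ_\infty$, where $\langle g\rangle=\lim g$ whenever the limit is finite. By Lemma 4.1,

$$\operatorname{tr}\log F=\mathcal L(p,\kappa).$$

Here $\operatorname{tr}$ is the trace on $\mathbb T$ that extracts the terms $p^a\kappa^b$. It follows that

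$$\log C=\mathcal L(p,p\kappa)+\mathcal L(p\kappa,\kappa)-\mathcal L(p,\kappa)-N\sum_n\frac{1-t^n}{n(1-q^n)}\frac{(p\kappa)^n}{1-(p\kappa)^n}.$$

This vanishes, because

$$\frac p{(1-p)(1-p\kappa)}+\frac{p\kappa}{(1-p\kappa)(1-\kappa)}=\frac p{(1-p)(1-\kappa)}.$$

So (4.1) holds.

### 4.4 The product formula

For $\Psi=\varphi(X|Y)$, equation (4.1) reads $\Psi=\tau_X(\Psi)E(Z)\tau_Y(\Psi)$. Every nonconstant monomial $X^\beta Y^\gamma$ of $\Psi$ has $\beta,\gamma\ne0$. The maps $\tau_X,\tau_Y$ preserve this property and raise total degree, so iterating the equation converges.

Put $Z_{a,b}^\beta=q^{ab(\beta,\beta)/2}X^{a\beta}Y^{b\beta}$. Then $\tau_XZ_{a,b}=Z_{a+b,b}$ and $\tau_YZ_{a,b}=Z_{a,a+b}$. By the Euclidean algorithm, iteration gives

$$\Psi=\prod_{r\in\mathbb Q_{>0}}E(Z_{a_r,b_r}),$$

with $r$ increasing from left to right. Normal ordering gives the formula of Theorem A. That formula is symmetric under $r\mapsto1/r$, $x\leftrightarrow s$, and $E$ is invariant under $t\mapsto q/t$. ∎

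## 5. Proof of Theorem B

The coefficients of $f$ are Laurent polynomials in $t$, so we may put $t=q^{k+1}$.

### 5.1 The singular vector

Identify $M_\lambda$ with $U^-$. Write $\Phi_\lambda m_\lambda=\mathbf j=\sum_\nu\mathbf j_\nu$, with $\mathbf j_\nu\in U^-_{-\nu}\otimes V[\bar\nu]$. This vector is singular:

$$(\mathsf e_i\otimes1)\,\mathbf j_{\nu+\alpha_i}=-v^{(\lambda-\nu,\alpha_i)}(1\otimes\mathsf e_i)\,\mathbf j_\nu.\tag{5.1}$$

We record two consequences.

**(S1)** Let $\mathcal M$ be in category $\mathcal O$. If $\mathcal M\hat\otimes V$ has a nonzero singular vector of weight $\eta$, then $\mathcal M$ has a singular vector of some weight $\eta'$ with $V[\overline{\eta-\eta'}]\ne0$. To see this, take a highest nonzero component.

**(S2)** Suppose $V[\bar\nu]=0$ for every singular weight $\lambda_0-\nu\ne\lambda_0$ of $M_{\lambda_0}$. Then $\Phi_\lambda$ is regular at $\lambda_0$. Indeed, for each $\nu\ne0$, either $\mathbf j_\nu=0$ or the linear system (5.1) for $\mathbf j_\nu$ has full column rank at $\lambda_0$.

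Let $\Theta=1-(v-v^{-1})\sum\mathsf f_i\otimes\mathsf e_i+\cdots$ be the quasi-$R$-matrix, which intertwines the coproduct with its bar-conjugate [Lu, 4.1.2]. By (5.1), the components $\mathbf j'_\nu=q^{(\nu,\nu)/2}s^\nu\mathbf j_\nu$ define the singular vector for the conjugate coproduct. We obtain the equation of [ABRR]:

$$\mathbf j=\Theta\,\mathbf j'.\tag{5.2}$$

It determines $\mathbf j$ recursively, and shows that the coefficients of $\Xi$ are rational in $s$.

### 5.2 Equality up to a central factor

We use two facts about $U_v(\mathfrak{sl}_2)$ and its $(2k+1)$-dimensional module. Put $u=q^{-\ell-1}$.

1. [EK1] The trace over $L_\ell$ is $e^{k\alpha/2}\prod_{j=1}^k(1-q^jz)$ times the Macdonald polynomial of degree $\ell-k$, and is zero if $\ell<k$. By rationality, the normalized trace over $M_\ell$ is $\Xi_i=\prod_{j=1}^k(1-q^jz)\,F_i$.
2. [EV] For large integers $\ell$, the restriction of $\Phi_\ell$ to $M_{-\ell-2}$ is $A(u)\Phi_{-\ell-2}$, where
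$$A(u)=(-1)^k\prod_{j=1}^k\frac{[\ell+1+j]_v}{[\ell+1-j]_v}=\frac{\text{const}}{E_\circ(u)}.$$

Regard $\Xi$ as an operator in $X,Y$, and write $\Xi=\Xi_iG$. We claim that $G$ is $\sigma_i$-invariant.

Fix a coset of $\mathbb Z\alpha_i$ in $Q$. Take $\ell=(\lambda,\alpha_i)$ a large integer, and $\lambda$ otherwise generic. The only singular weights of $M_\lambda$ are $\lambda$ and $r_i\cdot\lambda$ (dot action). By (S2), $\Phi_\lambda$ is regular. By (S1) and fact 2, it restricts to $A(u)\Phi_{r_i\cdot\lambda}$ on the submodule $M_{r_i\cdot\lambda}$.

Consider the sum of the spaces $M_\lambda[\lambda-\beta]$ over $\beta$ in the coset. It is free of finite rank over the polynomials in $\mathsf f_i$. So it has a Verma flag for the $i$-th $U_v(\mathfrak{sl}_2)$, and this flag splits because its highest weights are dominant. The corresponding part of $M_{r_i\cdot\lambda}$ has a flag by antidominant Verma modules. By characters, it is the sum of the socles.

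Fact 1 identifies $G_\beta$ with the trace of $\Phi_\lambda$ on the multiplicity space of highest weight $\lambda-\beta$. Passing to socles and using fact 2 gives

$$A(u)\,G_{r_i\beta}(r_i\cdot\lambda)=A(q^{(\beta,\alpha_i)}u)\,G_\beta(\lambda).$$

This holds on a Zariski dense set of $\lambda$, and it is (2.3). The claim follows.

The factors of $\Omega(X)$ with $\alpha\ne\alpha_i$ multiply to a unit of $\hat{\mathcal B}_i$. So $F_i^{-1}\Omega^{-1}\Xi$ is $\sigma_i$-invariant. By Proposition 3.1, $F^{-1}\Omega^{-1}\Xi$ is $\sigma_i$-invariant for all $i$.

It is therefore a series in $p$ with $W$-invariant rational coefficients. Invariance under translations forces these coefficients to depend on $\kappa$ alone. Thus

$$\Xi=c(p,\kappa)\,\Omega f.\tag{5.3}$$

### 5.3 Reduction to the Heisenberg subalgebra

We use the following standard results on PBW bases, coproducts and the $R$-matrix [Be, KT, Da]. Let $h_{i,\pm n}\in U^\pm$ ($1\le i<N$, $n\ge1$) be the imaginary root vectors, normalized to act as Drinfeld's generators at level zero. Let $\mathcal H$ be the polynomial algebra in the $h_{i,-n}$. Let $\mathcal P\subset U^-$ be generated by $\mathcal H$ and the root vectors of weights $-(\alpha+n\delta)$, with $\alpha$ a positive finite root and $n\ge0$.

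- $U^-$ is a free right $\mathcal P$-module with a homogeneous basis, and the coproduct maps $\mathcal P$ into $\mathcal P\otimes U$.
- The coproduct of $h_{i,-n}$ is $h_{i,-n}\otimes K_\delta^{-n}+1\otimes h_{i,-n}$, plus terms whose first factor has weight outside $\mathbb Z\delta$.
- $\Theta=\Theta_+\Theta_0\Theta_-$ with $\Theta_+\in\mathcal P\hat\otimes U^+$. The nonconstant terms of $\Theta_\pm$ have weights $(-\nu,\nu)$ with $\pm\bar\nu>0$. Moreover
$$\Theta_0=\exp\Big(-(v-v^{-1})\sum_{n,i,j}\frac n{[n]_v}\tilde C_{ij}(v^n)\,h_{i,-n}\otimes h_{j,n}\Big),$$
where $\tilde C(v)$ is the inverse of the quantum Cartan matrix of $\mathfrak{sl}_N$.

The vector $\omega$ is an eigenvector of the $h_{i,\pm n}$, say with eigenvalues $\eta_{i,\pm n}$. So $\Theta_0(1\otimes\omega)=\exp(\sum b_n)\otimes\omega$, with $b_n$ linear in the $h_{i,-n}$.

Equation (5.2) expresses $\mathbf j_\nu-\mathbf j'_\nu$ through lower components. By induction, $\mathbf j$ and $\mathbf j'$ have limits in the sense of §4.2. These limits form the unique normalized solution of (5.2) such that $\mathbf j_\nu=0$ for $\bar\nu<0$, $\mathbf j'_\nu=0$ for $\bar\nu>0$, and $\mathbf j'_{n\delta}=\kappa^n\mathbf j_{n\delta}$. Hence

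$$\lim\mathbf j=\Theta_+\Big(e^{\sum b_n/(1-\kappa^n)}\otimes\omega\Big),\qquad \lim\mathbf j'=\Theta_-^{-1}\Big(e^{\sum\kappa^nb_n/(1-\kappa^n)}\otimes\omega\Big).$$

In particular $\lim\mathbf j\in\mathcal P\hat\otimes V$.

The coproduct maps $U^-$ into $U^-\otimes U$. So $\lim\Xi$ is the graded trace on $U^-$ of the operator $T$, defined as the weight-preserving part of

$$y\mapsto(1\otimes\omega^*)\Big(\sum y_{(1)}\otimes y_{(2)}\Big)\lim\mathbf j.$$

The operator $T$ preserves $\mathcal P$. Let $y'$ be an element of the homogeneous $\mathcal P$-basis of $U^-$, and let $y\in\mathcal P$. Then $T(y'y)=y'T(y)$ modulo the submodule generated by basis elements of smaller height. Therefore

$$\lim\Xi=\frac{\operatorname{ch}U^-}{\operatorname{ch}\mathcal P}\operatorname{Tr}_{\mathcal P}T.$$

The finite parts of the weights of $\mathcal P$ lie in a pointed cone, and vanish only on $\mathcal H$. So

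$$\mathrm{CT}\log\lim\Xi=-(N-1)\log(p;p)_\infty+\log\frac{\operatorname{Tr}_{\mathcal H}T}{\operatorname{ch}\mathcal H}.\tag{5.4}$$

For the same reason, $T$ acts on $\mathcal H$ by the shift $h_{i,-n}\mapsto h_{i,-n}+\eta_{i,-n}$, followed by multiplication by $e^{\sum b_n/(1-\kappa^n)}$.

In one variable $h$ of degree $n$, the map $g(h)\mapsto e^{ah}g(h+\eta)$ has graded trace

$$\sum_{m,r}p^{nm}\binom mr\frac{(a\eta)^r}{r!}=\frac1{1-p^n}\exp\frac{a\eta\,p^n}{1-p^n}.$$

Thus the last term of (5.4) equals

$$\sum_n\frac{\gamma_n\,p^n}{(1-p^n)(1-\kappa^n)},\qquad \gamma_n=-(v-v^{-1})\frac n{[n]_v}\sum_{i,j}\tilde C_{ij}(v^n)\,\eta_{i,-n}\eta_{j,n}.$$

### 5.4 The constants

The $q$-character of $V$ [FR] is a sum over sequences $i_1\le\dots\le i_{Nk}$ in $\{1,\dots,N\}$. An entry $i_r=i$ contributes $\mathsf Y_{i,av^{2r+i-1}}\mathsf Y^{-1}_{i-1,av^{2r+i}}$. A factor $\mathsf Y_{i,b}$ contributes $[n]_vb^{\pm n}/n$ to the eigenvalue of $h_{i,\pm n}$.

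For $\omega$, each $i$ occurs $k$ times. Put $y=v^{2k+1}$ and $d_n=v^n+v^{-n}-y^n-y^{-n}$, so that $d_n=(v^n-v^{-n})\varepsilon_n$. Summing geometric series gives

$$\eta_{i,\pm n}=\pm\frac{(avy^i)^{\pm n}d_n}{n(v-v^{-1})},\qquad n\gamma_n=\frac{d_n^2}{v^n-v^{-n}}\sum_{i,j}\tilde C_{ij}(v^n)\,y^{n(j-i)}.$$

It suffices to treat $n=1$ and then replace $v$ by $v^n$. Solving the tridiagonal system gives

$$\sum_j\tilde C_{ij}y^j=\frac1{d_1}\Big(y^i-\frac{[N-i]_v+y^N[i]_v}{[N]_v}\Big),\qquad\text{so}\qquad \sum_{i,j}\tilde C_{ij}y^{j-i}=\frac N{d_1}-\frac{d_N}{[N]_v\,d_1^2}.$$

Hence $n\gamma_n=N\varepsilon_n-\varepsilon_{Nn}$. On the other hand, Lemma 4.1 gives

$$\mathrm{CT}\log\lim(\Omega f)=-N\log(p;p)_\infty+N\sum_n\frac{\varepsilon_n\,p^n}{n(1-p^n)(1-\kappa^n)}.$$

Comparing with (5.3) and (5.4) yields $c=(p;p)_\infty H(p,\kappa)$. ∎

## 6. Proof of Theorem C

For generic $t$, put $g_\mu(x)=f(x|s_\mu)$. No denominator in (1.1) vanishes there.

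**Lemma 6.1.** The series $e^\mu g_\mu$ is $W$-invariant. The coefficient of each nonzero term of (1.1) at $s_\mu$ is a product of factors $(1-q^{-a}t^{-b})^{\pm1}$ with $a,b\ge0$ and $a+b>0$. In particular, $g_\mu$ can be specialized to $t=q^{k+1}$.

*Proof.* Write the coordinates of $s_\mu$ as $q^{\mu_j}t^{-j}$, with integers $\mu_j\ge\mu_{j+1}$. Each $i$-component of $F$ lies in $\mathcal B_iF_i$. It therefore sends $e^\mu$ to an $r_i$-invariant Laurent polynomial, because $F_ie^\mu$ is a Macdonald polynomial and $\mathcal B_i$ preserves symmetric Laurent polynomials. The sum of the components converges $t^{-1}$-adically in each coefficient. This proves invariance.

Write $w^l_j=q^{\mu^l_j}t^{-j}$. The term contains the factors $(q^{\mu^l_{i+1}-\mu^l_i})_{\theta_{il}}$. By descending induction on $l$, it vanishes unless $\mu^l_{i+1}\le\mu^{l-1}_i\le\mu^l_i$ for all $i<l$. These inequalities give the stated signs of all exponents in (1.1). ∎

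**Lemma 6.2.** Put $\Lambda=\mu+k\rho$. At $t=q^{k+1}$,

$$\chi_\mu=e^\Lambda\,(p;p)_\infty H(p,\kappa_\mu)\,\Omega(x)\,g_\mu(x).$$

*Proof.* If $\eta\ne\eta'$ lie in $W\cdot\Lambda$, then $V[\overline{\eta-\eta'}]=0$. Indeed, the $N$ coordinates of $\overline{\eta-\eta'}$ sum to zero and are not all zero. Each is a difference of two terms of a sequence whose gaps are at least $k+1$. So some coordinate is at most $-k-1$, whereas all coordinates of weights of $V$ are at least $-k$.

All composition factors of $M_\Lambda$ have highest weights in $W\cdot\Lambda$. By (S2), $\Phi_\eta$ is regular at each $\eta\in W\cdot\Lambda$.

Let $\mathcal M$ be a subquotient of $M_\Lambda$ with an intertwiner $\mathcal M\to\mathcal M\hat\otimes V$. Let $\eta$ be a weight of maximal height. Let $\mathcal M'$ be generated by $\mathcal M[\eta]$, and let $\mathcal M''\subset\mathcal M'$ be the largest submodule without the weight $\eta$.

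The induced maps $\mathcal M'\to(\mathcal M/\mathcal M')\hat\otimes V$ and $\mathcal M''\to(\mathcal M'/\mathcal M'')\hat\otimes V$ vanish. Otherwise (S1), applied to the image of a highest vector outside the kernel, would contradict the first paragraph. The quotient $\mathcal M'/\mathcal M''$ is a sum of copies of $L_\eta$, whose intertwiner is unique up to a scalar.

Iterating, the trace over $\mathcal M$ is a locally finite linear combination of the traces over the $L_\eta$. For the Verma modules $M_\eta$ these relations are unitriangular. Inverting them and applying Theorem B, we find that

$$\tilde\chi=\frac{\chi_\mu}{(p;p)_\infty H(p,\kappa_\mu)\,\Omega}$$

is a locally finite combination of the series $e^\eta f(x|q^{-\eta-\rho})$ with $\eta\in W\cdot\Lambda$.

Write $\tau_X(F)\Delta(Z)=\sum X^\beta T_\beta(Y)$. The $T_\beta$ are polynomials and $T_0=1$. Define

$$\mathcal Te^\eta=q^{(|\eta+\rho|^2-|\Lambda+\rho|^2)/2}\sum_\beta T_\beta(q^{-\eta-\rho})\,e^{\eta-\beta}.$$

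By (4.1), $\mathcal T$ fixes each of the series above, hence $\tilde\chi$. Specializing (4.1) first at $s_\mu$ and then at $t=q^{k+1}$ shows that it also fixes $e^\Lambda g_\mu$.

The series $e^{-k\rho}\tilde\chi$ is $W$-invariant, by fact 1 of §5.2 and the integrability of $L_\Lambda$. Suppose $e^{-k\rho}\tilde\chi-e^\mu g_\mu\ne0$, and let $\nu<\mu$ be a maximal weight in it. By $W$-invariance, $\nu$ is dominant. Invariance under $\mathcal T$ gives

$$0=|\mu+(k+1)\rho|^2-|\nu+(k+1)\rho|^2=(\mu-\nu,\ \mu+\nu+2(k+1)\rho).$$

The right side is positive, a contradiction. ∎

**The denominator.** By [Sh, Proposition 1.8], $g_0=1/(p;p)_\infty$. Since $\kappa_0=t^{-N}$, we have $-\varepsilon_{Nn}/(1-\kappa_0^n)=\sum_{j=1}^kq^{Njn}$. Hence

$$H(p,\kappa_0)=\prod_{j=1}^k\frac1{(q^{Nj}p;p)_\infty},\qquad H(\kappa_0,\kappa)=\prod_{j=1}^k\frac1{(q^{-Nj};\kappa)_\infty}.\tag{6.1}$$

As $\operatorname{mult}(n\delta)=N-1$, Lemma 6.2 gives (1.2). It also gives the identification predicted by Shiraishi, with its normalization:

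$$J_\mu=e^\mu\,(p;p)_\infty\,\frac{H(p,\kappa_\mu)}{H(p,\kappa_0)}\,g_\mu(x).\tag{6.2}$$

**Evaluation and symmetry.** Let $t$ be generic again. Since $\deg_tE_\beta\le\operatorname{ht}\beta$, Theorem A shows that the coefficient of $x^\beta s^\gamma$ in $\varphi$ has $t$-degree at most $\min(\operatorname{ht}\beta,\operatorname{ht}\gamma)$. So $\varphi(s_\nu|s_\mu)$ converges $t^{-1}$-adically. Bispectral duality gives

$$g_\mu(s_\nu)\,\Pi(s_\mu)=g_\nu(s_\mu)\,\Pi(s_\nu).\tag{6.3}$$

All four factors lie in $\mathbb Q[[q^{-1},t^{-1}]]$. This follows from Lemma 6.1 and the formula

$$\log\Pi(s)=\sum_n\frac{1-t^{-n}}{n(1-q^{-n})}{\sum_\alpha}'s^{n\alpha}.$$

We may therefore put $t=q^{k+1}$ in (6.3). Then $\Pi(s)^{-1}=\prod'_\alpha\prod_{j=0}^k(1-q^{-j}s^\alpha)$.

The series $H(\kappa_\nu,\kappa_\mu)$ converges because $\varepsilon_{Nn}\kappa_\nu^n=O(q^{-Nn})$. A term of height $m$ in $g_\mu(s_\nu)$ is bounded by $|q|^{-m}\big(\frac{|q|+1}{|q|-1}\big)^{2m}$, and the number of such terms grows subexponentially. So the evaluations also converge absolutely for large $|q|$.

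Taking $\nu=0$ in (6.3) and substituting into (6.2) gives

$$J_\mu(t^\rho)=t^{(\mu,\rho)}\,\frac{(\kappa_0;\kappa_0)_\infty\,\Pi(s_0)\,H(\kappa_0,\kappa_\mu)}{(\kappa_\mu;\kappa_\mu)_\infty\,\Pi(s_\mu)\,H(\kappa_0,\kappa_0)}.$$

By (6.1), this is (1.3). Finally,

$$\frac{J_\mu(q^\nu t^\rho)}{J_\mu(t^\rho)}=q^{(\mu,\nu)}\,g_\mu(s_\nu)\Pi(s_\mu)\,\frac{(\kappa_\mu;\kappa_\mu)_\infty(\kappa_\nu;\kappa_\nu)_\infty}{(\kappa_0;\kappa_0)_\infty\Pi(s_0)}\cdot\frac{H(\kappa_\nu,\kappa_\mu)H(\kappa_0,\kappa_0)}{H(\kappa_\nu,\kappa_0)H(\kappa_0,\kappa_\mu)}.$$

The logarithm of the last ratio is

$$-\sum_n\frac{\varepsilon_{Nn}}n\Big(\frac1{1-\kappa_\mu^n}-\frac1{1-\kappa_0^n}\Big)\Big(\frac1{1-\kappa_\nu^n}-\frac1{1-\kappa_0^n}\Big).$$

It is symmetric in $\mu$ and $\nu$. Together with (6.3), this proves (1.4). ∎

## References

- [ABRR] D. Arnaudon, E. Buffenoir, E. Ragoucy, Ph. Roche, *Universal solutions of quantum dynamical Yang–Baxter equations*, Lett. Math. Phys. 44 (1998).
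- [Be] J. Beck, *Convex bases of PBW type for quantum affine algebras*, Comm. Math. Phys. 165 (1994).
- [BF] A. Braverman, M. Finkelberg, *Semi-infinite Schubert varieties and quantum K-theory of flag manifolds*, J. Amer. Math. Soc. 27 (2014).
- [CNO] E. Carlsson, N. Nekrasov, A. Okounkov, *Five dimensional gauge theories and vertex operators*, Mosc. Math. J. 14 (2014).
- [Cha] O. Chalykh, *Macdonald polynomials and algebraic integrability*, Adv. Math. 166 (2002).
- [Che] I. Cherednik, *Double Affine Hecke Algebras*, Cambridge, 2005.
- [Da] I. Damiani, *La R-matrice pour les algèbres quantiques de type affine non tordu*, Ann. Sci. ÉNS 31 (1998).
- [DK] P. Di Francesco, R. Kedem, *The non-stationary $\widehat{\mathfrak{gl}}_N$ affine Laumon function and its difference equation*, arXiv:2611.17719.
- [Et] P. Etingof, *Quantum integrable systems and representations of Lie algebras*, J. Math. Phys. 36 (1995).
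- [EK1] P. Etingof, A. Kirillov Jr., *Macdonald's polynomials and representations of quantum groups*, Math. Res. Lett. 1 (1994).
- [EK2] P. Etingof, A. Kirillov Jr., *On the affine analogue of Jack and Macdonald polynomials*, Duke Math. J. 78 (1995).
- [EV] P. Etingof, A. Varchenko, *Dynamical Weyl groups and applications*, Adv. Math. 167 (2002).
- [FR] E. Frenkel, N. Reshetikhin, *The q-characters of representations of quantum affine algebras and deformations of W-algebras*, Contemp. Math. 248 (1999).
- [KT] S. Khoroshkin, V. Tolstoy, *The universal R-matrix for quantum untwisted affine Lie algebras*, Funct. Anal. Appl. 26 (1992).
- [Ko] P. Koroteev, *The Diamond of Integrability*, arXiv:2612.14966.
- [LNS] E. Langmann, M. Noumi, J. Shiraishi, *Basic properties of non-stationary Ruijsenaars functions*, SIGMA 16 (2020), 105.
- [Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
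- [M] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.
- [Ne] A. Neguţ, *Affine Laumon spaces and integrable systems*, arXiv:1112.1756.
- [NS] M. Noumi, J. Shiraishi, *A direct approach to the bispectral problem for the Ruijsenaars–Macdonald q-difference operators*, arXiv:1206.5364.
- [RSV] E. Rains, Y. Sun, A. Varchenko, *Affine Macdonald conjectures and special values of Felder–Varchenko functions*, arXiv:1610.01917.
- [RW] E. Rains, S. O. Warnaar, *A Nekrasov–Okounkov formula for Macdonald polynomials*, J. Algebraic Combin. 48 (2018).
- [Sh] J. Shiraishi, *Affine screening operators, affine Laumon spaces, and conjectures concerning non-stationary Ruijsenaars functions*, arXiv:1903.07495.
- [Su] Y. Sun, *Traces of intertwiners for quantum affine $\mathfrak{sl}_2$ and Felder–Varchenko functions*, Comm. Math. Phys. 347 (2016).
- [Xu] X. Xu, *Etingof trace, path hypergeometric functions and integrable systems*, arXiv preprint, 2004.
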